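\documentclass[a4paper,12pt]{amsart}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\A{\mathbf{A}}
\def\bb{\mathbf{b}}
\def\nf{\mathbf{n}}
\def\eps{\varepsilon}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\F{\mathbb{F}}
\def\AA{\mathcal{A}}
\def\BB{\mathcal{B}}
\def\EE{\mathcal{E}}
\def\GG{\mathcal{G}}
\def\LL{\mathcal{L}}
\def\MM{\mathcal{M}}
\def\NN{\mathcal{N}}
\def\PP{\mathcal{P}}
\def\QQ{\mathcal{Q}}
\def\RR{\mathcal{R}}
\def\SS{\mathcal{S}}
\def\TT{\mathcal{T}}
\def\UU{\mathcal{U}}
\def\div{\operatorname{div}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
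\def\gen{\operatorname{gen}}
\def\osc{\operatorname{osc}}
\def\err{\operatorname{err}}
\def\refine{\mathtt{refine}}
\def\set#1#2{\{#1\,:\,#2\}}
\newcommand{\enorm}[1]{|\hspace*{-.3mm}|\hspace*{-.3mm}|#1|\hspace*{-.3mm}|\hspace*{-.3mm}|}
\newcommand{\eprod}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\def\Cwp{C_{\rm wp}}
\def\Cmark{C_{\rm mark}}
\def\Ccon{C_{\rm con}}
\def\Ccea{C_{\rm cea}}
\def\Clin{C_{\rm lin}}
\def\qlin{q_{\rm lin}}
\def\Copt{C_{\rm opt}}

\title[Instance optimality of adaptive FVM]{Instance optimality of adaptive vertex-centered\\ finite volume methods for general\\ second-order linear elliptic PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the adaptive vertex-centered finite volume method with standard D\"orfler marking converges linearly and is instance optimal for every bulk parameter $0<\theta<1$. The result covers non-symmetric and indefinite problems, central and upwind fluxes, and arbitrarily coarse initial meshes. It strengthens the rate optimality theorem of Erath and Praetorius [arXiv:1709.07181], which requires dual regularity, a fine initial mesh, a small bulk parameter, and a second marking step. The proof also applies to lowest-order finite elements, for which instance optimality of D\"orfler marking appears to be new even for the Poisson problem.
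\end{abstract}

\maketitle

\section{Introduction}

An adaptive method is \emph{rate optimal} if it attains every algebraic convergence rate that some sequence of meshes attains. It is \emph{instance optimal} if each mesh it generates is, up to a constant, as accurate as any mesh with a fixed fraction of its refinements. We prove the second, stronger property for the vertex-centered finite volume method (FVM).

\subsection{Model problem}
Let $\Omega\subset\R^d$, $d=2,3$, be a bounded polyhedral Lipschitz domain with boundary $\Gamma$ and conforming initial triangulation $\TT_0$. For $f\in L^2(\Omega)$, we consider
\begin{align}\label{eq:model}
 \div(-\A\nabla u+\bb u)+cu=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\Gamma.
\end{align}
The matrix $\A$ is symmetric and uniformly positive definite, and
\begin{align}\label{eq:data}
 \A\in W^{1,\infty}(T)^{d\times d}\text{ for all }T\in\TT_0,\qquad
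 \bb\in W^{1,\infty}(\Omega)^d,\qquad c\in L^\infty(\Omega).
\end{align}
With the $L^2(\Omega)$ scalar product $(\cdot,\cdot)$ and $\LL v:=\div(\bb v)+cv$, we put
\begin{align*}
 \eprod vw:=(\A\nabla v,\nabla w),\qquad \enorm v^2:=\eprod vv,\qquad
 \AA(v,w):=\eprod vw+(\LL v,w).
\end{align*}
A weak solution is a function $u\in H^1_0(\Omega)$ with $\AA(u,w)=(f,w)$ for all $w\in H^1_0(\Omega)$. The only further assumption on the PDE is that
\begin{align}\label{eq:wellposed}
 \enorm v\le\Cwp\sup_{w\in H^1_0(\Omega)\setminus\{0\}}\frac{\AA(v,w)}{\enorm w}
 \quad\text{for all }v\in H^1_0(\Omega).
\end{align}
By the Fredholm alternative, this is equivalent to unique solvability. It holds with $\Cwp=1$ if $\frac12\div\bb+c\ge0$.

\subsection{Adaptive FVM}
For the finite element method (FEM), convergence with optimal rates goes back to~\cite{doerfler,bdd,ste07,ckns}. We refer to~\cite{ffp,feischl} for non-symmetric problems and to~\cite{axioms} for an axiomatic account. Indefinite problems on coarse initial meshes are treated in~\cite{bhp}. There, the estimates start at some unspecified step, and they need well-posedness on the limit space, which can be enforced by additional marking.

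Without coarsening, the optimal rates in these works require a small bulk parameter~$\theta$, and the axioms alone cannot give more~\cite{dk}. Diening and Storn~\cite{ds} recently proved rate optimality for all $0<\theta<1$ for Lagrange FEM and the Poisson problem. Instance optimality is known for an algorithm with coarsening~\cite{bdd} and for a modified maximum strategy in two dimensions~\cite{dks,ip}. For the standard maximum strategy, rates are obtained in~\cite{li}. We are not aware of an instance optimality result for the standard loop with D\"orfler marking.

FVM has no Galerkin orthogonality, and its test spaces are not nested. The quasi-orthogonality results for nested Petrov--Galerkin schemes in~\cite{feischl,gantumur,fn} therefore do not apply directly. Optimal rates for adaptive FVM are due to Erath and Praetorius, first for pure diffusion~\cite{ep16} and then for~\eqref{eq:model} in~\cite[Theorems~12 and~15]{ep17}. The latter result concerns central fluxes and has the following hypotheses:
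\begin{itemize}
\item[(H1)] $\frac12\div\bb+c\ge0$, and the dual problem is $H^{1+s}$-regular for some $s>0$;
\item[(H2)] $\TT_0$ is sufficiently fine;
\item[(H3)] a second marking step is performed for the oscillations, and it is assumed to enlarge the marked set by at most a fixed factor;
\item[(H4)] $\theta$ is sufficiently small.
\end{itemize}
Convergence for upwind fluxes is left open in~\cite[Section~5]{ep17}.

\subsection{Contributions and outline}
We remove (H1)--(H4), include upwinding, and replace rate optimality by instance optimality. Let $\TT_\ell$, $u_\ell$, and $\eta_\ell$ be the meshes, solutions, and estimators of the adaptive loop (Algorithm~\ref{algorithm}), and let $\err(\TT)$ be the best total error~\eqref{eq:err} available on a mesh $\TT$. Theorem~\ref{thm:optimal} states that, for every $0<\theta<1$, every $\ell$, and every mesh $\TT_\diamond$ obtained from $\TT_0$ by conforming bisection,
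\begin{align*}
 \Copt\,(\#\TT_\diamond-\#\TT_0)\le\#\TT_\ell-\#\TT_0
 \quad\Longrightarrow\quad
 \err(\TT_\ell)\le\Copt\err(\TT_\diamond).
\end{align*}
Moreover, $\err(\TT_\ell)$ converges linearly (Theorem~\ref{thm:linear}), and $\enorm{u-u_\ell}+\eta_\ell$ is equivalent to $\err(\TT_\ell)$ in all but at most $N_0$ steps (Proposition~\ref{prop:cea}). All constants, including $N_0$, are independent of $f$. There are no exceptional steps if $\TT_0$ is fine enough. On coarse meshes they are unavoidable, because the FVM matrix can be singular (Section~\ref{sec:singular}).

The proof has three parts. First, the estimator is concentrated on few elements (Proposition~\ref{prop:concentration}). For the Poisson problem and FEM, this property was introduced in~\cite{ds} and derived from fractional Sobolev stability of the Ritz projection. We give a multilevel proof of a version which needs neither Galerkin orthogonality nor discrete stability. Second, a pigeonhole argument (Lemma~\ref{lem:pair}) replaces quasi-orthogonality. Third, we compare $\TT_\ell$ only with that part of $\TT_\diamond$ which the algorithm itself creates within the next few steps. The resulting bounds for the numbers of marked elements telescope, and this gives instance optimality.

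Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:afvm} contains the main results. Section~\ref{sec:examples} discusses singular systems and the classical upwind error indicator.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
We write $\|\cdot\|_\omega$ and $(\cdot,\cdot)_\omega$ for the norm and scalar product of $L^2(\omega)$, and we omit $\omega=\Omega$. A set of simplices used as a domain stands for its union. Named constants and those hidden in $\lesssim$ and $\simeq$ may depend on $\Omega$, $\TT_0$, $\Cwp$, the ellipticity constant of $\A$, and bounds for the norms in~\eqref{eq:data}. Further dependencies are stated. Note that
\begin{align}\label{eq:L}
 \|\LL v\|\lesssim\enorm v\quad\text{and}\quad|(\LL v,w)|\lesssim\|v\|\,\enorm w
 \quad\text{for all }v,w\in H^1_0(\Omega).
\end{align}

\subsection{Triangulations and mesh-refinements}
We use newest vertex bisection and suppose the usual matching condition for the reference edges of $\TT_0$; see~\cite{bdd,ste08}. For $d=2$, every triangulation can be labeled in this way.

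Let $\F$ be the set of all closed simplices obtainable from $\TT_0$ by bisections, and let $\gen(T)$ be the number of bisections which lead to $T\in\F$. Two such simplices are nested or have disjoint interiors. Only finitely many shapes occur, and
\[
 h_T:=|T|^{1/d}\simeq\diam(T)\simeq2^{-\gen(T)/d}.
\]
Let $\T$ be the set of conforming triangulations $\TT\subset\F$ of $\Omega$. We denote by $\BB(\TT)\subset\F$ the set of simplices which have been bisected to produce $\TT$, so that $\#\BB(\TT)=\#\TT-\#\TT_0$. We write $\TT\preceq\TT_\star$ if $\TT_\star$ refines $\TT$, i.e., if $\BB(\TT)\subseteq\BB(\TT_\star)$. For $\MM\subseteq\TT$, let $\refine(\TT,\MM)\in\T$ be the coarsest refinement of $\TT$ in which all elements of $\MM$ are bisected.

For $\UU\subseteq\TT$, let $\NN(\UU)$ be the set of elements of $\TT$ which intersect an element of $\UU$, and let $\omega(T)$ be the union of $\NN(\{T\})$. Intersecting elements of $\TT$ have comparable size, and $\#\NN(\UU)\lesssim\#\UU$. We need three further properties.
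\begin{itemize}
\item[(R1)] For $\TT,\TT'\in\T$, there are $\TT\vee\TT',\TT\wedge\TT'\in\T$ with $\BB(\TT\vee\TT')=\BB(\TT)\cup\BB(\TT')$ and $\BB(\TT\wedge\TT')=\BB(\TT)\cap\BB(\TT')$. Both meshes are subsets of $\TT\cup\TT'$.
\item[(R2)] If $\TT_{k+1}=\refine(\TT_k,\MM_k)$ for $0\le k<\ell$, then $\#\TT_\ell-\#\TT_0\lesssim\sum_{k<\ell}\#\MM_k$.
\item[(R3)] If $K\in\TT$ and $T\in\refine(\TT,\{K\})\setminus\TT$, then $h_K+\dist(T,K)\lesssim h_T$.
\end{itemize}
For (R2)--(R3), see~\cite[Sections~5--6]{ste08}. Conformity of $\TT\vee\TT'$ is shown in~\cite[Lemma~3.7]{ckns}. To see that $\TT\wedge\TT'$ is conforming, let $K\in\TT$ and $K'\in\TT'$ both belong to it. Since $K'$ is a union of elements of $\TT$, the convex set $K\cap K'$ is a union of subsimplices of $K$. Hence it is empty or a single subsimplex of $K$. By symmetry, the same holds for $K'$.

\subsection{Discrete spaces}
Let $\PP^0(\TT)$ be the space of $\TT$-piecewise constants and $\Pi_\TT$ the $L^2$-projection onto it. Likewise, $\Pi_n$ takes the integral mean on each simplex of generation $n$. Let $\SS^1_0(\TT)\subset H^1_0(\Omega)$ be the space of continuous $\TT$-piecewise affine functions which vanish on $\Gamma$. The Scott--Zhang projection $I_\TT:H^1_0(\Omega)\to\SS^1_0(\TT)$ from~\cite{sz} satisfies
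\begin{align}\label{eq:sz}
 h_T^{-1}\|v-I_\TT v\|_T+h_T^{-1/2}\|v-I_\TT v\|_{\partial T}+\|\nabla I_\TT v\|_T\lesssim\|\nabla v\|_{\omega(T)}
 \quad\text{for all }T\in\TT.
\end{align}
Its local projection property shows that
\begin{align}\label{eq:szlocal}
 v-I_\TT v=0\ \text{ outside }\NN(\TT\setminus\TT_\star),\quad\text{if }\TT\preceq\TT_\star\text{ and }v\in\SS^1_0(\TT_\star).
\end{align}
We also use Veeser's localization of the best approximation error~\cite{veeser}: For shape-regular conforming triangulations of a Lipschitz domain and all $w\in H^1_0(\Omega)$,
\begin{align}\label{eq:veeser}
 \min_{v\in\SS^1_0(\TT)}\|\nabla(w-v)\|^2\lesssim\sum_{T\in\TT}\min_{p\in\R^d}\|\nabla w-p\|_T^2.
\end{align}

\subsection{Vertex-centered finite volume method (FVM)}
Let $a_i$ be the nodes of $\TT\in\T$ and $\varphi_i$ the hat functions. The barycentric control volume of $a_i$ is $V_i:=\set{x\in\overline\Omega}{\varphi_i(x)\ge\varphi_j(x)\text{ for all }j}$. For an edge $a_ia_j$, let $\tau_{ij}:=V_i\cap V_j$, with unit normal $\nf_{ij}$ pointing out of $V_i$. A \emph{discrete solution} is a function $u_\TT\in\SS^1_0(\TT)$ with
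\begin{align}\label{eq:fvm}
 \sum_j\int_{\tau_{ij}}\big(-\A\nabla u_\TT+\bb\,(u_\TT)_{ij}\big)\cdot\nf_{ij}\,ds+\int_{V_i}cu_\TT\,dx=\int_{V_i}f\,dx
\end{align}
for all interior nodes $a_i$. The \emph{central scheme}, which is that of~\cite{ep17}, uses $v_{ij}:=v|_{\tau_{ij}}$. An \emph{upwind scheme} uses
\[
 v_{ij}:=\lambda_{ij}v(a_i)+\lambda_{ji}v(a_j)\quad\text{with}\quad\lambda_{ij}=1-\lambda_{ji}\in[0,1].
\]
The weights may be given by any fixed rule which depends only on $\A,\bb,c$ and on the elements containing the edge $a_ia_j$. This includes full upwinding according to the sign of $\int_{\tau_{ij}}\bb\cdot\nf_{ij}\,ds$, as well as weights based on local P\'eclet numbers. As a third scheme we admit \emph{FEM}, where~\eqref{eq:fvm} is replaced by $\AA(u_\TT,\varphi_i)=(f,\varphi_i)$.

One of these schemes is fixed from now on. Each leads to square linear systems, which we do not assume to be regular.

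\subsection{Weighted-residual a~posteriori error estimator}
For $v\in\SS^1_0(\TT)$, define $R(v):=f+\div(\A\nabla v)-\LL v$ elementwise. On an interior facet $F=T\cap T'$, let $J(v):=(\A\nabla v|_T-\A\nabla v|_{T'})\cdot\nf_T$ with the outer normal $\nf_T$ of $T$. The indicators are
\begin{align}\label{eq:eta}
\begin{split}
 \eta(T,v)^2&:=h_T^2\|R(v)\|_T^2+\gamma(T,v)^2+h_T^2\beta_T^2\|\nabla v\|_T^2,\\
 \gamma(T,v)^2&:=h_T\|J(v)\|_{\partial T\setminus\Gamma}^2.
\end{split}
\end{align}
For the central scheme and FEM, we set $\beta_T:=0$ and obtain the estimator of~\cite{ep17}. For upwind schemes, we set $\beta_T:=\|\bb\|_{L^\infty(T)}+h_T\|\nabla\bb\|_{L^\infty(T)}$. Section~\ref{sec:upwind} relates this choice to the classical upwind indicator.

The indicators depend only on the simplex $T$ and the function $v$. They are also defined for all descendants $T\in\F$ of elements of $\TT$, and $J(v)$ vanishes in the interior of the elements of $\TT$. We write $\eta(\UU,v)^2:=\sum_{T\in\UU}\eta(T,v)^2$, and similarly for $\gamma$.

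The next lemma states the usual stability and reduction properties; cf.~\cite{ckns}.

\begin{lemma}\label{lem:estimator}
Let $v,w\in\SS^1_0(\TT)$. If $\UU\subseteq\TT$ and $h_T\le H$ for all $T\in\UU$, then
\begin{align}\label{eq:stab}
 \gamma(\UU,v)\lesssim\|\nabla v\|_{\NN(\UU)},\qquad
 |\eta(\UU,v)-\eta(\UU,w)|\lesssim\gamma(\UU,v-w)+H\enorm{v-w}.
\end{align}
In particular, $|\eta(\UU,v)-\eta(\UU,w)|\lesssim\enorm{v-w}$. If $\UU\subset\F$ consists of non-overlapping simplices $T\subseteq K\in\TT$ with $h_T\le r\,h_K$, then
\begin{align}\label{eq:red}
 \eta(\UU,v)^2\le r\,\eta(K,v)^2\quad\text{and}\quad\gamma(\UU,v)^2\le r\,\gamma(K,v)^2.
\end{align}
\end{lemma}

\begin{proof}
Since $\nabla v$ is piecewise constant, we have $h_T\|\nabla v|_T\|_{\partial T}^2\lesssim\|\nabla v\|_T^2$ and $\|R(v)-R(w)\|_T\lesssim\|v-w\|_{H^1(T)}$. The triangle inequality gives~\eqref{eq:stab}. For~\eqref{eq:red}, use $h_T\le h_K$, $\beta_T\le\beta_K$, and $J(v)=0$ in the interior of $K$.
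\end{proof}

It is classical to view FVM as a perturbation of FEM; see~\cite{bankrose} and~\cite[Lemma~9]{ep17}. We represent the perturbation by a piecewise constant vector field.

\begin{lemma}\label{lem:G}
For each $\TT\in\T$, there is an affine map $G_\TT:\SS^1_0(\TT)\to\PP^0(\TT)^d$ such that $u_\TT\in\SS^1_0(\TT)$ is a discrete solution if and only if
\begin{align}\label{eq:perturbed}
 \AA(u_\TT-u,v)=(G_\TT(u_\TT),\nabla v)\quad\text{for all }v\in\SS^1_0(\TT).
\end{align}
For all $v,w\in\SS^1_0(\TT)$, $T\in\TT$, and $\TT_\star\succeq\TT$, it holds that
\begin{align}
 \|G_\TT(w)\|_T&\lesssim\eta(T,w),\tag{G1}\label{eq:G1}\\
 \|G_\TT(w)-G_\TT(v)\|_T&\lesssim h_T\|w-v\|_{H^1(\omega(T))}\lesssim\|w-v\|_{\omega(T)},\tag{G2}\label{eq:G2}\\
 G_\TT(w)&=G_{\TT_\star}(w)\quad\text{outside }\NN(\TT\setminus\TT_\star).\tag{G3}\label{eq:G3}
\end{align}
Moreover, every discrete solution satisfies the reliability estimate
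\begin{align}\label{eq:reliable}
 \enorm{u-u_\TT}\lesssim\eta(\TT,u_\TT).
\end{align}
\end{lemma}

\begin{proof}
Elementwise integration by parts shows that
\begin{align}\label{eq:residual}
 \AA(u-w,v)=(R(w),v)-\sum_F(J(w),v)_F\quad\text{for all }v\in H^1_0(\Omega),
\end{align}
where $F$ runs through the interior facets. For FEM, let $G_\TT:=0$. For FVM and an affine function $p$ on $T$, let $p^*:=p(a_i)$ on $V_i\cap T$. Define $G_\TT(w)|_T\in\R^d$ by
\begin{align}\label{eq:defG}
\begin{split}
 (G_\TT(w),\nabla p)_T&=(R(w),p^*-p)_T-\tfrac12(J(w),p^*-p)_{\partial T\setminus\Gamma}\\
 &\qquad-\sum_{\text{edges }a_ia_j\text{ of }T}\big(p(a_i)-p(a_j)\big)\int_{\tau_{ij}\cap T}\bb\cdot\nf_{ij}\,(w_{ij}-w)\,ds
\end{split}
\end{align}
for all such $p$. This is possible because the right-hand side vanishes for constant $p$.

Insert $w$ into~\eqref{eq:fvm} and apply the divergence theorem on each $V_i\cap T$. The right-hand side minus the left-hand side of~\eqref{eq:fvm} then equals
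\[
 D_i(w):=\int_{V_i}R(w)\,dx-\sum_F\int_{V_i\cap F}J(w)\,ds-\sum_j\int_{\tau_{ij}}\bb\cdot\nf_{ij}\,(w_{ij}-w)\,ds.
\]
By~\eqref{eq:residual}--\eqref{eq:defG}, we have $\sum_iv(a_i)D_i(w)=\AA(u-w,v)+(G_\TT(w),\nabla v)$ for all $v\in\SS^1_0(\TT)$. This proves~\eqref{eq:perturbed}.

On $T$, we have $|p^*-p|+|p(a_i)-p(a_j)|\lesssim h_T|\nabla p|$ and $|\bb\cdot\nf_{ij}(w_{ij}-w)|\lesssim h_T\beta_T|\nabla w|$. These bounds give~\eqref{eq:G1}. They also give the first estimate of~\eqref{eq:G2} for the first and third terms in~\eqref{eq:defG}. For the second term, note that $p^*-p$ has mean zero on each facet $F=T\cap T'$. By~\eqref{eq:data}, $J(w-v)$ differs from a constant on $F$ by at most $Ch_T(|\nabla(w-v)|_T|+|\nabla(w-v)|_{T'}|)$. Together with an inverse estimate, this proves~\eqref{eq:G2}.

The right-hand side of~\eqref{eq:defG} involves the mesh only through $T$ and the weights of its edges. This proves~\eqref{eq:G3}. Finally, for $v\in H^1_0(\Omega)$, we obtain from~\eqref{eq:perturbed}, \eqref{eq:residual}, \eqref{eq:sz}, and~\eqref{eq:G1} that
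\[
 \AA(u-u_\TT,v)=\AA(u-u_\TT,v-I_\TT v)-(G_\TT(u_\TT),\nabla I_\TT v)\lesssim\eta(\TT,u_\TT)\,\enorm v.
\]
Hence~\eqref{eq:wellposed} yields~\eqref{eq:reliable}.
\end{proof}

\subsection{Total error and comparison of meshes}
We measure the quality of $\TT\in\T$ by the best total error
\begin{align}\label{eq:err}
 \err(\TT):=\min_{v\in\SS^1_0(\TT)}\big(\enorm{u-v}+\eta(\TT,v)\big).
\end{align}
It is defined whether or not the discrete system is solvable. By~\eqref{eq:red} and~\eqref{eq:reliable},
\begin{align}\label{eq:monotone}
 \err(\TT_\star)\le\err(\TT)\ \text{ for }\TT\preceq\TT_\star,\qquad\text{and}\qquad\err(\TT)\lesssim\eta(\TT,u_\TT)
\end{align}
for every discrete solution $u_\TT$.

For the central scheme and FEM, the standard efficiency estimate~\cite{verfuerth} gives $\osc_\TT(v)\le\eta(\TT,v)\lesssim\enorm{u-v}+\osc_\TT(v)$ for all $v\in\SS^1_0(\TT)$. Here $\osc_\TT$ arises from~\eqref{eq:eta} by subtracting the element and facet means of $R(v)$ and $J(v)$. Thus $\err(\TT)$ is equivalent to $\min_v(\enorm{u-v}+\osc_\TT(v))$, the total error of~\cite[Proposition~5]{ep17}. For upwind schemes, $\err(\TT)$ also contains the first-order consistency term from~\eqref{eq:eta}.

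The following estimate is a variant of the lower diamond estimate of~\cite{dks}.

\begin{lemma}\label{lem:meet}
There is $C_\wedge\ge1$ such that $\err(\TT\wedge\TT')\le C_\wedge(\err(\TT)+\err(\TT'))$ for all $\TT,\TT'\in\T$.
\end{lemma}

\begin{proof}
Let $v$ and $v'$ attain $\err(\TT)$ and $\err(\TT')$, and let $t:=\err(\TT)+\err(\TT')$. On each element of $\TT\wedge\TT'$, at least one of $\nabla v$ and $\nabla v'$ is constant. Hence~\eqref{eq:veeser} provides $y\in\SS^1_0(\TT\wedge\TT')$ with $\enorm{u-y}\lesssim t$. By (R1) and Lemma~\ref{lem:estimator},
\[
 \eta(\TT\wedge\TT',y)\le\eta(\TT,y)+\eta(\TT',y)\lesssim t+\enorm{y-v}+\enorm{y-v'}\lesssim t.\qedhere
\]
\end{proof}

\section{Adaptive FVM}\label{sec:afvm}

\subsection{Adaptive algorithm}
We analyze the standard adaptive loop. As in~\cite{bhp}, it needs an instruction for the case of a singular matrix.

\begin{algorithm}\label{algorithm}
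{\bfseries Input:} $\TT_0$, $0<\theta\le1$, and $\Cmark\ge1$.\\
{\bfseries Loop:} For $\ell=0,1,2,\dots$, do the following.
\begin{itemize}
\item[\rm(i)] \textbf{Solve:} If the linear system on $\TT_\ell$ is regular, compute its solution $u_\ell$. Otherwise, let $\MM_\ell$ consist of one element of $\TT_\ell$ with maximal $h_T$, and go to~{\rm(iv)}.
\item[\rm(ii)] \textbf{Estimate:} Compute $\eta(T,u_\ell)$ for all $T\in\TT_\ell$, and put $\eta_\ell:=\eta(\TT_\ell,u_\ell)$.
\item[\rm(iii)] \textbf{Mark:} Choose $\MM_\ell\subseteq\TT_\ell$, of minimal cardinality up to the factor $\Cmark$, with
\begin{align}\label{eq:doerfler}
 \theta\,\eta_\ell^2\le\eta(\MM_\ell,u_\ell)^2.
\end{align}
\item[\rm(iv)] \textbf{Refine:} Put $\TT_{\ell+1}:=\refine(\TT_\ell,\MM_\ell)$.
\end{itemize}
{\bfseries Output:} The meshes $\TT_\ell$ and, for regular systems, $u_\ell$ and $\eta_\ell$.
\end{algorithm}

We call a step \emph{regular} if its linear system is regular, and we write $\err_\ell:=\err(\TT_\ell)$.

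\subsection{Concentration of the estimator}
The goal of this subsection is the following counterpart of the estimator concentration of~\cite{ds}. The case $\TT_\star=\TT$, where $\RR$ is empty, is also of interest: It shows that a discrete solution can be far from quasi-optimal only if its estimator is concentrated on large elements.

\begin{proposition}\label{prop:concentration}
There is $\Ccon>0$, and for each $\delta>0$ there are $C_\delta,H_\delta>0$, with the following property. Let $\TT\preceq\TT_\star$, and let $u_\TT$ be any discrete solution on $\TT$. Then there is $\RR\subseteq\TT$ with $\#\RR\le C_\delta\,\#(\TT\setminus\TT_\star)$ and
\begin{align}\label{eq:concentration}
 \eta\big(\set{T\in\TT\setminus\RR}{h_T\le H_\delta},u_\TT\big)\le\delta\,\eta(\TT,u_\TT)+\Ccon\err(\TT_\star).
\end{align}
\end{proposition}

The proof follows three lemmas, which involve only the principal part of the PDE. We fix $\TT\in\T$. For $g\in L^2(\Omega)^d$, define $Wg\in\SS^1_0(\TT)$ by
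\[
 \eprod{Wg}v=(g,\nabla v)\quad\text{for all }v\in\SS^1_0(\TT).
\]
Then $\gamma(\TT,Wg)\lesssim\enorm{Wg}\lesssim\|g\|$. A \emph{size function} is a map $\rho:\overline\Omega\to(0,2\diam(\Omega)]$ with $|\rho(x)-\rho(y)|\le|x-y|$ for all $x,y$.

\begin{lemma}\label{lem:size}
For each size function $\rho$, there is a coarsest mesh $\TT[\rho]\in\T$ whose elements satisfy $h_T\le\min_T\rho$. Its elements also satisfy $\max_T\rho\lesssim h_T$. If $K\in\F$ and $\max_K\rho\le h_K$, then $K$ is a union of elements of $\TT[\rho]$.
\end{lemma}

\begin{proof}
Start with $\TT_0$, and apply $\refine(\cdot,\{K\})$ as long as the current mesh has an element $K$ with $h_K>\min_K\rho$. There are only finitely many such $K\in\F$, so the process stops. Every mesh with the required property must bisect all these $K$. Therefore it refines all intermediate meshes, and the final mesh is the coarsest one.

For $T\in\TT[\rho]\cap\TT_0$, we have $\rho\lesssim1\lesssim h_T$. Any other $T\in\TT[\rho]$ was created by marking some $K$ as above, and (R3) gives
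\[
 \max_T\rho\le\min_K\rho+\diam(K)+\dist(T,K)+\diam(T)\lesssim h_T.
\]
For the last claim, an element $T\in\TT[\rho]$ which overlaps $K$ has $h_T\le h_K$, so $T\subseteq K$.
\end{proof}

The next lemma says that $Wg$ has little content on scales finer than that of $g$.

\begin{lemma}\label{lem:decay}
There is $\alpha>0$ such that, for all size functions $\rho$ and all $g\in\PP^0(\TT[\rho])^d$,
\begin{align}
 \min_{v\in\SS^1_0(\TT[\eps\rho])}\enorm{Wg-v}&\lesssim\eps^\alpha\|g\|\quad\text{for all }0<\eps\le1,\label{eq:decay1}\\
 \gamma\big(\set{T\in\TT}{h_T\le\eps\min\nolimits_T\rho},Wg\big)&\lesssim\eps^\alpha\|g\|\quad\text{for all }\eps>0.\label{eq:decay2}
\end{align}
\end{lemma}

\begin{proof}
Estimate~\eqref{eq:decay2} is trivial for $\eps>1$. By monotonicity, it therefore suffices to treat $\eps=2^{-j}$ with $j\in\N_0$. Let $\TT^j:=\TT\wedge\TT[2^{-j}\rho]$, so that $\TT^0\preceq\TT^1\preceq\dots\preceq\TT$. Replacing $g$ by $\Pi_\TT g$ does not change $w:=Wg$. Hence we may assume $g\in\PP^0(\TT^0)^d$. Each $K\in\TT^k$ is a union of elements of $\TT[2^{-k}\rho]$, and thus
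\begin{align}\label{eq:lowersize}
 2^{-k}\max_K\rho\lesssim h_K\quad\text{for all }K\in\TT^k.
\end{align}
Put $r:=2^{-1/2}$. We proceed in three steps.

{\bf Step~1.} We begin with a strengthened Cauchy--Schwarz inequality as in multilevel theory~\cite{yserentant}. Let $k\le j$, $p\in\PP^0(\TT^k)^d$, $v\in\SS^1_0(\TT)$, and $\psi:=v-I_{\TT^j}v$. We claim that
\begin{align}\label{eq:scs}
 |(p,\nabla\psi)|+|(\A p,\nabla\psi)|\lesssim r^{j-k}\|p\|\,\enorm v.
\end{align}
Let $T\in\TT^j$ with $\psi|_T\ne0$. By~\eqref{eq:szlocal}, $T$ meets an element of $\TT^j\setminus\TT\subseteq\TT[2^{-j}\rho]$ in some point $x$. If $K\in\TT^k$ contains $T$, then~\eqref{eq:lowersize} gives $h_T\lesssim2^{-j}\rho(x)\lesssim2^{k-j}h_K$. Summing~\eqref{eq:sz} over these $T$, we get
\[
 \sum_{K\in\TT^k}\big(\|\psi\|_K^2+h_K^{-1}\|\psi\|_{\partial K}^2\big)\lesssim2^{k-j}\enorm v^2.
\]
Integration by parts on $K$ bounds both $|(p,\nabla\psi)_K|$ and $|(\A p,\nabla\psi)_K|$ by a multiple of $\|p\|_K(\|\psi\|_K+h_K^{-1/2}\|\psi\|_{\partial K})$. This proves~\eqref{eq:scs}.

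{\bf Step~2.} Let $w_j$ be the $\eprod\cdot\cdot$-orthogonal projection of $w$ onto $\SS^1_0(\TT^j)$, and let $w_{-1}:=0$. Put $x_0:=\|g\|$ and $x_k:=\enorm{w_k-w_{k-1}}$ for $k\ge1$, as well as
\[
 d_j:=\enorm{w-w_j},\qquad s_j:=\sum_{k=0}^jr^{j-k}x_k^2.
\]
With $v:=w-w_j$ and $\psi$ as in Step~1, orthogonality and~\eqref{eq:scs} yield
\[
 d_j^2=\eprod{w-w_j}\psi=(g,\nabla\psi)-\sum_{k=0}^j\eprod{w_k-w_{k-1}}\psi\lesssim d_j\sum_{k=0}^jr^{j-k}x_k\lesssim d_j\,s_j^{1/2}.
\]
Thus $d_j^2\le Cs_j$. Since $d_{j+1}^2=d_j^2-x_{j+1}^2$ and $s_{j+1}=rs_j+x_{j+1}^2$, it follows that
\[
 d_{j+1}^2+s_{j+1}=d_j^2+rs_j\le\Big(1-\frac{1-r}{1+C}\Big)(d_j^2+s_j).
\]
Hence $d_j^2+s_j\lesssim2^{-2\alpha j}\|g\|^2$ for some $\alpha>0$. This proves~\eqref{eq:decay1}.

{\bf Step~3.} Let $\UU$ be the set in~\eqref{eq:decay2} for $\eps=2^{-j}$. If $T\in\UU$ and $T\subseteq K\in\TT^k$, then~\eqref{eq:lowersize} gives $h_T\lesssim2^{k-j}h_K$. Lemma~\ref{lem:estimator} therefore shows that
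\[
 \gamma(\UU,w)\le\gamma(\UU,w-w_j)+\sum_{k=0}^j\gamma(\UU,w_k-w_{k-1})\lesssim d_j+\sum_{k=0}^jr^{j-k}x_k\lesssim d_j+s_j^{1/2}.
\]
With Step~2, this proves~\eqref{eq:decay2}.
\end{proof}

\begin{lemma}\label{lem:sparse}
For each $\delta>0$, there is $C'_\delta>0$ with the following property. If $g\in\PP^0(\TT)^d$ vanishes outside $\QQ\subseteq\TT$, then there is $\RR\subseteq\TT$ with
\[
 \#\RR\le C'_\delta\,\#\QQ\quad\text{and}\quad\gamma(\TT\setminus\RR,Wg)\le\delta\,\|g\|.
\]
\end{lemma}

\begin{proof}
We may assume $\QQ\ne\emptyset$. Let $m\in\N$ be a parameter, and put $q:=2^{-\alpha/d}$.

{\bf Step~1.} We approximate $g$ by few Haar terms. For $K\in\F$ of generation $n$, let $\Delta_Kg:=(\Pi_{n+1}-\Pi_n)g$ on $K$ and $\Delta_Kg:=0$ elsewhere. Then $g=\Pi_0g+\sum_K\Delta_Kg$ is a finite orthogonal sum. It runs only over those $K$ which strictly contain an element of $\QQ$.

Call a simplex a \emph{junction} if it belongs to $\QQ$ or if both of its children contain elements of $\QQ$. There are at most $2\#\QQ$ junctions. If $K$ occurs in the sum and is not a junction, exactly one of its children contains elements of $\QQ$. Descending through these children, we obtain a chain $K=K_k\supset\dots\supset K_0$ which ends at the first junction $K_0$. We write $k(K):=k$, with $k(K)=0$ for junctions. Since $g$ vanishes on $K\setminus K_0$, it holds for $k\ge1$ that
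\[
 \|\Delta_Kg\|^2=|K|^{-1}\Big|\int_{K_0}g\,dx\Big|^2=2^{1-k}\|\Delta_{K_1}g\|^2.
\]
For given $k$, either of $K_0$ and $K_1$ determines $K$. Therefore $\Lambda:=\set K{k(K)\le m}$ satisfies
\begin{align}\label{eq:haar}
 \#\Lambda\le2(m+1)\,\#\QQ\quad\text{and}\quad\sum_{K\notin\Lambda}\|\Delta_Kg\|^2\le2^{1-m}\|g\|^2.
\end{align}

Let $\RR$ consist of all $T\in\TT$ with $\gen(T)\le m$, and of all $T\in\TT$ such that
\[
 |\gen(T)-\gen(K)|\le m\quad\text{and}\quad\dist(T,K)\le2^{(2m-\gen(K))/d}\quad\text{for some }K\in\Lambda.
\]
A comparison of volumes shows that $\#\RR\lesssim2^m+2^{3m}\#\Lambda\lesssim(m+1)2^{3m}\#\QQ$.

Let $\Lambda_n:=\set{K\in\Lambda}{\gen(K)=n}$, $g_n:=\sum_{K\in\Lambda_n}\Delta_Kg$, and $\GG_k:=\set{T\in\TT}{\gen(T)=k}$. In the next two steps, we prove that
\begin{align}\label{eq:offdiagonal}
 \gamma(\GG_k\setminus\RR,Wg_n)\lesssim q^{\max\{m,|k-n|\}}\|g_n\|\quad\text{for all }k,n\in\N_0.
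\end{align}
We may assume that $\Lambda_n$ and $\GG_k$ are nonempty.

{\bf Step~2.} Let $k\ge n-m$. Define
\[
 \rho(x):=\min\set{h_K}{K\in\F,\ \gen(K)=n+1}+\dist\Big(x,\bigcup\Lambda_n\Big).
\]
This is a size function, and Lemma~\ref{lem:size} shows that $g_n\in\PP^0(\TT[\rho])^d$. If $k>n+m$, every $T\in\GG_k$ satisfies $h_T\lesssim2^{-(k-n)/d}\min_T\rho$. If $|k-n|\le m$, every $T\in\GG_k\setminus\RR$ satisfies $h_T\lesssim2^{(m-n)/d}\le2^{-m/d}\min_T\rho$. In both cases, \eqref{eq:decay2} gives~\eqref{eq:offdiagonal}.

{\bf Step~3.} Let $k<n-m$. We use the symmetry of $\eprod\cdot\cdot$. Let $p:=\nabla Wg_n$ on $\NN(\GG_k)$ and $p:=0$ elsewhere. With the constant size function $\rho:=\min\set{h_T}{T\in\NN(\GG_k)}\simeq2^{-k/d}$, we have $p\in\PP^0(\TT[\rho])^d$.

Put $\eps:=C\,2^{-(n-k)/d}$, and suppose first that $\eps\le1$. For a sufficiently large constant $C$, Lemma~\ref{lem:size} shows that all elements of $\TT[\eps\rho]$ have generation at most $n$. Since $\Pi_ng_n=0$, we get $(g_n,\nabla v)=0$ for all $v\in\SS^1_0(\TT[\eps\rho])$. With the best approximation $v$ of $Wp$ from~\eqref{eq:decay1},
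\[
 \|p\|^2=(p,\nabla Wg_n)=\eprod{Wp}{Wg_n}=(g_n,\nabla(Wp-v))\lesssim\eps^\alpha\|g_n\|\,\|p\|.
\]
Hence $\|p\|\lesssim\eps^\alpha\|g_n\|$, and this bound is trivial for $\eps>1$. Since $\gamma(\GG_k,Wg_n)\lesssim\|p\|$ by~\eqref{eq:stab}, we obtain~\eqref{eq:offdiagonal}.

{\bf Step~4.} Young's convolution inequality, \eqref{eq:offdiagonal}, and $\sum_n\|g_n\|^2\le\|g\|^2$ give
\[
 \gamma\Big(\TT\setminus\RR,W\sum_ng_n\Big)\lesssim\sum_{i\in\mathbb Z}q^{\max\{m,|i|\}}\,\|g\|\lesssim(m+1)q^m\|g\|.
\]
Elements outside $\RR$ have generation larger than $m$. Thus~\eqref{eq:decay2} with $\rho:=\min_{T\in\TT_0}h_T$ yields $\gamma(\TT\setminus\RR,W\Pi_0g)\lesssim q^m\|g\|$. By~\eqref{eq:haar}, the remaining part of $g$ contributes at most a multiple of $2^{-m/2}\|g\|$. Choosing $m$ large in terms of $\delta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:concentration}]
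Let $v_\star\in\SS^1_0(\TT_\star)$ attain $t:=\err(\TT_\star)$, and put $X:=\eta(\TT,u_\TT)+t$. By~\eqref{eq:reliable}, we have $\enorm{v_\star-u_\TT}\lesssim X$.

{\bf Step~1.} Define
\[
 y:=I_\TT v_\star,\qquad z:=v_\star-y,\qquad w:=u_\TT-y,\qquad\QQ:=\NN(\NN(\TT\setminus\TT_\star)).
\]
Since $w=I_\TT(u_\TT-v_\star)$ and $z=w+v_\star-u_\TT$, it holds that $\enorm w+\enorm z\lesssim X$. For $T\in\TT\setminus\QQ$, we have $T\in\TT_\star$, and~\eqref{eq:szlocal} gives $z=0$ on $\omega(T)$. Therefore
\begin{align}\label{eq:y}
 \eta(\TT\setminus\QQ,y)=\eta(\TT\setminus\QQ,v_\star)\le t.
\end{align}
Extend $\LL(v_\star-u_\TT)$ by zero to a fixed ball containing $\overline\Omega$. Let $\Phi$ solve $-\Delta\Phi=\LL(v_\star-u_\TT)$ on this ball with zero boundary values. Then $\|\Phi\|_{H^2(\Omega)}\lesssim X$ by~\eqref{eq:L}. For $v\in\SS^1_0(\TT)$, identity~\eqref{eq:perturbed} gives
\[
 \eprod wv=\AA(u_\TT-v_\star,v)+(\LL(v_\star-u_\TT),v)+\eprod zv=\AA(u-v_\star,v)+(g,\nabla v),
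\]
where $g:=G+\nabla\Phi+\Pi_\TT(\A\nabla z)$ and $G:=G_\TT(u_\TT)$. Consequently, $\enorm{w-Wg}\lesssim t$.

{\bf Step~2.} Let $n\in\N$ and $\delta',H>0$ be parameters. Split $G=G_1+G_2+G_3$ into its parts on $\QQ$, on the remaining elements of generation at most $n$, and on the remaining elements of generation larger than $n$. Then $g=g_1+g_2+g_3$ with
\[
 g_1:=G_1+\Pi_\TT(\A\nabla z),\qquad g_2:=G_2+\Pi_n\nabla\Phi,\qquad g_3:=G_3+(1-\Pi_n)\nabla\Phi,
\]
and~\eqref{eq:G1} shows that $\|g_1\|+\|g_2\|\lesssim X$.

The field $g_1\in\PP^0(\TT)^d$ vanishes outside $\QQ$. Lemma~\ref{lem:sparse} provides $\RR'\subseteq\TT$ with $\#\RR'\le C'_{\delta'}\#\QQ$ and $\gamma(\TT\setminus\RR',Wg_1)\lesssim\delta'X$. Put $\RR:=\RR'\cup\QQ$ and $\UU:=\set{T\in\TT\setminus\RR}{h_T\le H}$.

The field $g_2$ is constant on each simplex of generation $n$. We apply~\eqref{eq:decay2} with the constant $\rho$ equal to the least size of these simplices, and obtain $\gamma(\UU,Wg_2)\lesssim(2^{n/d}H)^\alpha X$.

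Finally, \eqref{eq:G1}--\eqref{eq:G2} give $\|G\|_T\lesssim\eta(T,y)+h_T\|w\|_{H^1(\omega(T))}$. With~\eqref{eq:y} and the Poincar\'e inequality for $\nabla\Phi$, this yields $\gamma(\UU,Wg_3)\lesssim\|g_3\|\lesssim t+2^{-n/d}X$.

{\bf Step~3.} By~\eqref{eq:stab}, \eqref{eq:y}, and the preceding bounds,
\[
 \eta(\UU,u_\TT)\lesssim t+\gamma(\UU,w)+H\enorm w\lesssim t+\big(\delta'+2^{-n/d}+(2^{n/d}H)^\alpha+H\big)X.
\]
The hidden constants do not depend on $\delta'$, $n$, or $H$. We choose first $\delta'$ and $n$, and then $H=:H_\delta$, so that the resulting coefficient of $X$ is at most $\min\{\delta,1\}$. Since $\#\QQ\lesssim\#(\TT\setminus\TT_\star)$, the proposition follows.
\end{proof}

\subsection{Quasi-best approximation and linear convergence}
Our first application shows that the algorithm removes discrete instabilities by itself.

\begin{proposition}[\textbf{quasi-best approximation}]\label{prop:cea}
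Let $0<\theta\le1$. There are constants $H,\Ccea>0$ and $N_0\in\N_0$, depending on $\theta$, such that the set of \emph{exceptional steps}
\[
 \EE:=\set{\ell\in\N_0}{h_T>H\text{ for some }T\in\MM_\ell}
\]
satisfies $\#\EE\le N_0$. Every step $\ell\notin\EE$ is regular and satisfies
\begin{align}\label{eq:cea}
 \err_\ell\le\enorm{u-u_\ell}+\eta_\ell\le\Ccea\err_\ell.
\end{align}
In particular, $\EE=\emptyset$ if $h_T\le H$ for all $T\in\TT_0$.
\end{proposition}

\begin{proof}
Let $\delta:=\theta^{1/2}/2$ and $H:=H_\delta$. Each simplex is marked at most once. Hence $\#\EE\le N_0:=\#\set{T\in\F}{h_T>H}$.

Suppose that $h_T\le H$ for all elements of some $\TT\in\T$. A function $u_\TT$ in the kernel of the system on $\TT$ is a discrete solution for $f=0$, for which $u=0$ and $\err(\TT)=0$. Proposition~\ref{prop:concentration} with $\TT_\star=\TT$ gives $\eta(\TT,u_\TT)\le\frac12\eta(\TT,u_\TT)$. Thus $u_\TT=0$ by~\eqref{eq:reliable}. A singular step therefore marks an element with $h_T>H$ and belongs to $\EE$.

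For $\ell\notin\EE$, we combine~\eqref{eq:doerfler} with Proposition~\ref{prop:concentration} for $\TT_\star=\TT=\TT_\ell$ and get
\[
 2\delta\,\eta_\ell\le\eta(\MM_\ell,u_\ell)\le\delta\,\eta_\ell+\Ccon\err_\ell.
\]
With~\eqref{eq:reliable}, this proves the upper bound in~\eqref{eq:cea}. The lower bound holds by definition.
\end{proof}

The next lemma takes the place of quasi-orthogonality. As in~\cite{ffp,bhp}, the lower-order terms are handled by compactness. Here we use covering numbers, which makes the constants independent of $f$ and of the sequence of meshes.

\begin{lemma}\label{lem:pair}
For each $\eps>0$, there is $N\in\N$ with the following property. Let $t>0$, and let $v_1,\dots,v_N$ be discrete solutions on meshes $\TT^1\preceq\dots\preceq\TT^N$ with $\eta(\TT^k,v_k)\le t$ for all $k$. Then $\enorm{v_k-v_j}\le\eps t$ for some $j<k$.
\end{lemma}

\begin{proof}
It suffices to find $j<k$ with $\enorm{v_k-v_j}\lesssim\eps t$.

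{\bf Step~1.} By~\eqref{eq:reliable}, the functions $(u-v_k)/t$ lie in a fixed ball of $H^1_0(\Omega)$. By Rellich's theorem, this ball is covered by some number $N_\eps$ of sets of $L^2$-diameter at most $\eps$. We pass to a subsequence of length at least $N/N_\eps$ and relabel it, so that $\|v_k-v_1\|\le\eps t$ for all $k$. Put $G_k:=G_{\TT^k}(v_1)$. Then~\eqref{eq:G2} gives
\begin{align}\label{eq:frozen}
 \|G_{\TT^k}(v_k)-G_k\|\lesssim\eps t.
\end{align}

{\bf Step~2.} We claim that, for any indices $k_1<k_2<\cdots$,
\begin{align}\label{eq:variation}
 \sum_i\|G_{k_{i+1}}-G_{k_i}\|^2\lesssim t^2.
\end{align}
Let $\QQ_i:=\NN(\TT^{k_i}\setminus\TT^{k_{i+1}})\subseteq\TT^{k_i}$. By~\eqref{eq:G3}, \eqref{eq:G1}, and~\eqref{eq:red}, the $i$-th summand is bounded by a multiple of $\eta(\QQ_i,v_1)^2$.

If $T\in\QQ_i$, then $T$ intersects some $K\in\TT^{k_i}\setminus\TT^{k_{i+1}}$ with $h_K\simeq h_T$. For given $T$, the number of $K\in\F$ which intersect $T$ and have comparable size is uniformly bounded. Each of them belongs to $\TT^{k_i}\setminus\TT^{k_{i+1}}$ for at most one $i$. Hence each $T$ lies in a uniformly bounded number of sets $\QQ_i$. By~\eqref{eq:red}, the simplices obtained from elements of $\TT^1$ by exactly $n$ bisections have $\sum_T\eta(T,v_1)^2\le2^{-n/d}t^2$. Summation over $n\ge0$ proves~\eqref{eq:variation}.

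Now let $k_1:=1$, and let $k_{i+1}$ be the first $k>k_i$ with $\|G_k-G_{k_i}\|>\eps t$. By~\eqref{eq:variation}, this selects at most $1+C\eps^{-2}$ indices. For $N$ large in terms of $\eps$, there is hence a block $j,\dots,j+n$ with $n\ge\eps^{-2}$ and $\|G_k-G_j\|\le\eps t$ for all $k$ in the block.

{\bf Step~3.} Define $z\in H^1_0(\Omega)$ by $\eprod zv=\AA(u-v_1,v)+(G_j,\nabla v)$ for all $v\in H^1_0(\Omega)$. Then $\enorm z\lesssim t$. For $k$ in the block and $v\in\SS^1_0(\TT^k)$, we obtain from~\eqref{eq:perturbed}, \eqref{eq:frozen}, and~\eqref{eq:L} that
\[
 \eprod{v_k-v_1-z}v=(G_{\TT^k}(v_k)-G_j,\nabla v)-(\LL(v_k-v_1),v)\lesssim\eps t\,\enorm v.
\]
Thus $\enorm{v_k-v_1-z_k}\lesssim\eps t$, where $z_k$ is the $\eprod\cdot\cdot$-orthogonal projection of $z$ onto $\SS^1_0(\TT^k)$. Since $\sum_k\enorm{z_{k+1}-z_k}^2\le\enorm z^2\lesssim t^2$, there is some $j\le k<j+n$ with $\enorm{z_{k+1}-z_k}\lesssim\eps t$. For this $k$, it holds that $\enorm{v_{k+1}-v_k}\lesssim\eps t$.
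\end{proof}

\begin{theorem}[\textbf{linear convergence}]\label{thm:linear}
Let $0<\theta\le1$. There are $\Clin>0$ and $0<\qlin<1$, depending on $\theta$, such that
\begin{align}\label{eq:linear}
 \err_{\ell+n}\le\Clin\,\qlin^n\err_\ell\quad\text{for all }\ell,n\in\N_0.
\end{align}
Moreover, $\enorm{u-u_{\ell+n}}+\eta_{\ell+n}\le\Clin\,\qlin^n\,\eta_\ell$ whenever $\ell$ is regular and $\ell+n\notin\EE$.
\end{theorem}

\begin{proof}
{\bf Step~1.} Let $j<k$ be regular steps, and put $q_1:=(1-(1-2^{-1/d})\theta)^{1/2}<1$. From~\eqref{eq:red} and~\eqref{eq:doerfler}, we get $\eta(\TT_k,u_j)\le q_1\eta_j$. Hence Lemma~\ref{lem:estimator} gives
\[
 \eta_k\le q_1\eta_j+C\,\enorm{u_k-u_j}.
\]
Put $q_2:=(1+q_1)/2$, and take $N$ from Lemma~\ref{lem:pair} for $\eps:=(q_2-q_1)/C$. For each $t>0$, fewer than $N$ regular steps satisfy $q_2t<\eta_k\le t$. Otherwise, Lemma~\ref{lem:pair} would provide two such steps $j<k$ with $\eta_k\le q_1t+C\eps t=q_2t$.

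{\bf Step~2.} Suppose that $\err_{\ell+n}>\frac12\err_\ell$. By~\eqref{eq:monotone} and~\eqref{eq:cea}, there is a constant $C'>0$ with
\[
 C'\err_\ell\le\eta_k\le\Ccea\err_\ell\quad\text{for all }k\in\{\ell,\dots,\ell+n\}\setminus\EE.
\]
This range of values is covered by a fixed number $M$ of intervals $(q_2t,t]$. Step~1 shows that $n<n_0:=MN+N_0$. Consequently, $\err_{\ell+n_0}\le\frac12\err_\ell$ for all $\ell$. Together with monotonicity, this proves~\eqref{eq:linear}. The second claim follows from~\eqref{eq:cea} and~\eqref{eq:monotone} after enlarging $\Clin$.
\end{proof}

\subsection{Instance optimality and optimal algebraic convergence rates}
Proposition~\ref{prop:concentration} also yields a comparison lemma for all $\theta<1$. Lemmas of this type are due to~\cite{ste07} for small $\theta$, and to~\cite{ds} for all $\theta<1$, in the case of the Poisson problem.

\begin{lemma}\label{lem:comparison}
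Let $0<\theta<1$. There are $0<\kappa<1$ and $C>0$, depending on $\theta$ and $\Cmark$, such that for all $\ell\in\N_0$ with $\err_\ell>0$ and all $\TT_\star\succeq\TT_\ell$,
\[
 \err(\TT_\star)\le\kappa\err_\ell\quad\Longrightarrow\quad\#\MM_\ell\le C\,(\#\TT_\star-\#\TT_\ell).
\]
\end{lemma}

\begin{proof}
Since $\kappa<1$, we have $\TT_\star\ne\TT_\ell$ and hence $1\le\#(\TT_\ell\setminus\TT_\star)\le\#\TT_\star-\#\TT_\ell$. This settles singular steps, where $\#\MM_\ell=1$.

For a regular step, let $\delta:=(1-\theta)^{1/2}/2$. By~\eqref{eq:monotone}, we can fix $\kappa$ such that $\Ccon\kappa\err_\ell\le\delta\eta_\ell$. Take $\RR$ from Proposition~\ref{prop:concentration} and add all $T\in\TT_\ell$ with $h_T>H_\delta$. The enlarged set $\RR'$ satisfies $\eta(\TT_\ell\setminus\RR',u_\ell)^2\le(1-\theta)\eta_\ell^2$, so it fulfills the D\"orfler criterion. Therefore
\[
 \#\MM_\ell\le\Cmark\#\RR'\le\Cmark\big(C_\delta+\#\set{T\in\F}{h_T>H_\delta}\big)\,\#(\TT_\ell\setminus\TT_\star).\qedhere
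\]
\end{proof}

We come to the main result. The usual proof of rate optimality applies the comparison lemma to an overlay $\TT_k\vee\TT_\diamond$. This may count the same bisection of $\TT_\diamond$ in every step $k$. We use a smaller comparison mesh, so that each bisection is counted only a bounded number of times.

\begin{theorem}[\textbf{instance optimality}]\label{thm:optimal}
Consider Algorithm~\ref{algorithm} for the central scheme, an upwind scheme, or FEM, with any $0<\theta<1$. There is $\Copt\ge1$, depending on $\theta$ and $\Cmark$ but not on $f$, such that for all $\ell\in\N_0$ and all $\TT_\diamond\in\T$ with
\begin{align}\label{eq:competitor}
 \Copt\,(\#\TT_\diamond-\#\TT_0)\le\#\TT_\ell-\#\TT_0,
\end{align}
it holds that $\err(\TT_\ell)\le\Copt\err(\TT_\diamond)$. If $\ell$ is not one of the at most $N_0$ exceptional steps, then also
\begin{align}\label{eq:optimal}
 \enorm{u-u_\ell}+\eta_\ell\le\Copt\err(\TT_\diamond).
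\end{align}
\end{theorem}

\begin{proof}
With $\kappa$ from Lemma~\ref{lem:comparison}, put $\eps:=\kappa/(2C_\wedge)<1$. Fix $n\in\N$ with $\Clin\qlin^n\le\eps$. Suppose that
\begin{align}\label{eq:better}
 \err(\TT_\diamond)<\eps\err_\ell.
\end{align}
Then $\TT_\diamond\ne\TT_0$, and $\err(\TT_\diamond)<\eps\err_k$ for all $k\le\ell$. For $k<\ell$, define
\[
 \TT_{\star,k}:=\TT_k\vee(\TT_{k+n}\wedge\TT_\diamond)\succeq\TT_k.
\]
Monotonicity, Lemma~\ref{lem:meet}, and Theorem~\ref{thm:linear} give
\[
 \err(\TT_{\star,k})\le\err(\TT_{k+n}\wedge\TT_\diamond)\le C_\wedge\big(\err_{k+n}+\err(\TT_\diamond)\big)\le\kappa\err_k.
\]
Hence Lemma~\ref{lem:comparison} and (R1) show that
\[
 \#\MM_k\le C\,(\#\TT_{\star,k}-\#\TT_k)=C\,\#\Big(\BB(\TT_\diamond)\cap\big(\BB(\TT_{k+n})\setminus\BB(\TT_k)\big)\Big).
\]
The sets $\BB(\TT_k)$ increase with $k$. A simplex therefore belongs to $\BB(\TT_{k+n})\setminus\BB(\TT_k)$ for at most $n$ values of $k$. With (R2), we conclude that
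\[
 \#\TT_\ell-\#\TT_0\lesssim\sum_{k<\ell}\#\MM_k\le Cn\,\#\BB(\TT_\diamond)=Cn\,(\#\TT_\diamond-\#\TT_0).
\]
For sufficiently large $\Copt$, this contradicts~\eqref{eq:competitor}. Thus~\eqref{eq:better} fails, and $\err_\ell\le\eps^{-1}\err(\TT_\diamond)$. In view of~\eqref{eq:cea}, both claims follow once $\Copt\ge\eps^{-1}\max\{1,\Ccea\}$.
\end{proof}

For $s>0$, let
\[
 \|u\|_{\mathbb A_s}:=\sup_{N\in\N_0}(N+1)^s\min\set{\err(\TT)}{\TT\in\T,\ \#\TT-\#\TT_0\le N}.
\]
By~\eqref{eq:monotone}, this quantity is bounded by a multiple of the one in~\cite{ep17}, which has $\eta(\TT,u_\TT)$ in place of $\err(\TT)$. We thus obtain the conclusion of~\cite[Theorem~15]{ep17} without (H1)--(H4).

\begin{corollary}[\textbf{optimal algebraic convergence rates}]\label{cor:rates}
For all $0<\theta<1$, $s>0$, and $\ell\notin\EE$, it holds that
\[
 (\#\TT_\ell-\#\TT_0)^s\,\big(\enorm{u-u_\ell}+\eta_\ell\big)\le\Copt^{1+s}\,\|u\|_{\mathbb A_s}.
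\]
\end{corollary}

\begin{proof}
Apply~\eqref{eq:optimal} to a best mesh for $N:=\lfloor(\#\TT_\ell-\#\TT_0)/\Copt\rfloor$.
\end{proof}

\begin{remark}\label{rem:marking}
The proofs use the marking step~(iii) only through the following two properties, with any fixed $0<\theta_1,\theta_2\le1$ and $C>0$:
\begin{itemize}
\item[(M1)] $\theta_1\eta_\ell\le\eta(\MM_\ell,u_\ell)$;
\item[(M2)] $\#\MM_\ell\le C\,\#\RR$ for all $\RR\subseteq\TT_\ell$ with $\eta(\TT_\ell\setminus\RR,u_\ell)\le\theta_2\eta_\ell$.
\end{itemize}
Proposition~\ref{prop:cea} and Theorem~\ref{thm:linear} need only (M1), and they hold for any sequence in $\T$ with $\TT_{\ell+1}\succeq\refine(\TT_\ell,\MM_\ell)$, starting from any mesh. Both properties hold if step~(iii) is performed with $0<\theta<1$ for indicators which are elementwise equivalent to~\eqref{eq:eta}. They also hold for the algorithm of~\cite{ep17} with $\theta<1$ under (H3).
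\end{remark}

\begin{remark}
Besides (R1)--(R2), the proof of the first claim of Theorem~\ref{thm:optimal} uses only monotonicity of $\err$, Lemma~\ref{lem:meet}, estimate~\eqref{eq:linear}, and Lemma~\ref{lem:comparison}. For the Poisson problem with Lagrange elements of any fixed degree, the usual total error is monotone as well. The other three properties follow from~\cite{veeser}, from~\cite{ckns}, and from the extended comparison lemma of~\cite{ds}, respectively. Hence, on the meshes considered here, the algorithm of~\cite{ds} is also instance optimal.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Singular system on a coarse mesh}\label{sec:singular}
Exceptional steps occur even for coercive problems. Let $\TT_0$ split $\Omega=(-1,1)^2$ along its diagonals. Let $\varphi$ and $V$ be the hat function and the control volume of the only interior node. Take $\A=\mathbf I$, $c=0$, $f=1$, and $\bb=\mu\,(\partial_2\Psi,-\partial_1\Psi)$ with a smooth function $\Psi$ and $0\le\mu\le1$. The only matrix entry of the central scheme is
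\[
 4+\mu\int_{\partial V}\varphi\,\partial_s\Psi\,ds=4-\mu\int_{\partial V}\Psi\,\partial_s\varphi\,ds,
\]
where $\partial_s$ is the tangential derivative. On $\partial V$, the function $\varphi$ takes the values $1/2$ and $1/3$. Hence we can fix $\Psi$ such that the entry equals $4(1-\mu)$.

Since $\div\bb=0$, we have $\Cwp=1$. The coefficients and $\err(\TT_0)$ are bounded uniformly in $\mu$. However, the system has no solution for $\mu=1$, and $u_0=|V|\varphi/(4-4\mu)$ is unbounded as $\mu\to1$. Thus~\eqref{eq:cea} cannot hold in all steps.

\subsection{The classical upwind indicator}\label{sec:upwind}
Up to coefficient-dependent weights, the upwind error is usually measured by
\[
 \mu_\TT(T,v)^2:=h_T\sum_{\text{edges }a_ia_j\text{ of }T}\|\bb\cdot\nf_{ij}\,(v-v_{ij})\|_{\tau_{ij}\cap T}^2;
\]
cf.~\cite{clt,erath13}. Let $\widetilde\eta$ be the estimator obtained by putting $\mu_\TT(T,v)^2$ in place of $h_T^2\beta_T^2\|\nabla v\|_T^2$ in~\eqref{eq:eta}. This term lives on the non-nested dual meshes, which is the obstacle named in~\cite[Section~5]{ep17}.

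\begin{proposition}\label{prop:upwind}
Run Algorithm~\ref{algorithm} for an upwind scheme with $\widetilde\eta$ in place of $\eta$.
\begin{itemize}
\item[\rm(a)] For all $0<\theta\le1$, only finitely many steps are singular, and $\enorm{u-u_\ell}+\widetilde\eta_\ell\to0$.
\item[\rm(b)] If $\bb$ has no zero in $\overline\Omega$, then Proposition~\ref{prop:cea}, Theorems~\ref{thm:linear} and~\ref{thm:optimal}, and Corollary~\ref{cor:rates} remain valid, with constants which also depend on $\min|\bb|$.
\item[\rm(c)] These results remain valid for every $\bb\in W^{1,\infty}(\Omega)^d$ if the higher-order term $h_T^4\|\nabla\bb\|_{L^\infty(T)}^2\|\nabla v\|_T^2$ is added to $\mu_\TT(T,v)^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Clearly, $\mu_\TT(T,v)\lesssim h_T\beta_T\|\nabla v\|_T$. Hence $\widetilde\eta\lesssim\eta$ elementwise.

{\bf Step~1.} We prove (a). As in the proof of Proposition~\ref{prop:cea}, each singular step marks one of finitely many large simplices. By~\eqref{eq:defG} and the Cauchy--Schwarz inequality, \eqref{eq:G1} and thus~\eqref{eq:reliable} hold for $\widetilde\eta$. In particular, $\eta_\ell\lesssim\widetilde\eta_\ell+\enorm{u_\ell}\lesssim\widetilde\eta_\ell+\enorm u$.

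Suppose that $\widetilde\eta_\ell\ge t>0$ along an infinite subsequence. Along it, $\eta_\ell\lesssim(1+\enorm u/t)\,\widetilde\eta_\ell$, so D\"orfler marking for $\widetilde\eta$ implies (M1) with some fixed $\theta_1>0$. By Remark~\ref{rem:marking}, Theorem~\ref{thm:linear} applies to the subsequence and gives $\eta_\ell\to0$. This contradicts $t\le\widetilde\eta_\ell\lesssim\eta_\ell$. Hence $\widetilde\eta_\ell\to0$, and reliability proves (a).

{\bf Step~2.} Let $x_T$ be the barycenter of $T$, and let $c_0>0$. We show that
\begin{align}\label{eq:upwindlower}
 |\bb(x_T)|\ge c_0h_T\|\nabla\bb\|_{L^\infty(T)}\quad\Longrightarrow\quad h_T\beta_T\|\nabla v\|_T\lesssim\mu_\TT(T,v),
\end{align}
where constants may now depend on $c_0$. The premise gives $\beta_T\lesssim|\bb(x_T)|$.

Each face $\tau_{ij}\cap T$ contains $x_T$ and is orthogonal to $\nabla(\varphi_j-\varphi_i)|_T$. For the different edges of $T$, these vectors are pairwise non-parallel, and they still span $\R^d$ if one of them is omitted. Both facts hold uniformly, as there are only finitely many shapes. Hence two different edges satisfy $|\bb(x_T)\cdot\nf_{ij}|\gtrsim|\bb(x_T)|$.

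By the premise, $|\bb\cdot\nf_{ij}|\gtrsim|\bb(x_T)|$ holds on a $(d-1)$-dimensional ball of radius $\simeq h_T$ in each of the two faces. On such a ball, the $L^2$-norm of the affine function $v-v_{ij}$ is at least a multiple of $h_T^{(d+1)/2}$ times the length of its tangential gradient. The two tangential gradients together control $|\nabla v|$. This proves~\eqref{eq:upwindlower}.

{\bf Step~3.} If $\bb$ has no zero, the premise of~\eqref{eq:upwindlower} holds for all $T\in\F$ with one $c_0$. For general $\bb$, take $c_0=1$. Where the premise fails, we have $\beta_T\lesssim h_T\|\nabla\bb\|_{L^\infty(T)}$, and the term added in (c) controls $h_T^2\beta_T^2\|\nabla v\|_T^2$. Conversely, the added term never exceeds $h_T^2\beta_T^2\|\nabla v\|_T^2$. In both (b) and (c), the indicators are therefore elementwise equivalent to~\eqref{eq:eta}, and Remark~\ref{rem:marking} applies.
\end{proof}

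\section{Conclusions}
For the well-posed problem~\eqref{eq:model}--\eqref{eq:wellposed}, D\"orfler marking with any $0<\theta<1$ makes adaptive vertex-centered FVM linearly convergent and instance optimal. No regularity of the dual problem, no fine initial mesh, and no marking of oscillations are needed. The meshes are optimal in every step, and the computed solutions are optimal in all but a bounded number of steps. At $\theta=1$, linear convergence persists, but every element with a nonzero indicator is refined, so optimality cannot be expected.

Our constants depend on the coefficients, and we do not claim robustness for vanishing diffusion. The linear systems are assumed to be solved exactly. If $\bb$ has zeros and the classical upwind indicator is used without the higher-order term, we have proved convergence but not optimality.

\end{document}
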